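\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\opt}{\mathsf{Opt}}
\newcommand{\rej}{\mathsf{Rej}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\maxcolor}[1]{{\sf Max ${#1}$-Colorable Subgraph}}
\newcommand{\maxcut}[1]{{\sf Max ${#1}$-Cut}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{{\bf Asymptotically Optimal Inapproximability of\\ Maximum $k$-Colorable Subgraph}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
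Given a $k$-colorable graph, what fraction of its edges can an efficient algorithm color properly with $k$ colors? We determine the answer up to an additive $o(1/k^2)$. It is
\[
1-\frac1k+\frac{2\ln k-\ln\ln k+2\gamma_E-\ln(4\pi)+o(1)}{k^2},
\]
where $\gamma_E$ is Euler's constant. The Frieze--Jerrum algorithm attains this fraction, and we prove that exceeding it is NP-hard. The best earlier hardness factor was $1-\frac1k+O(\frac{\ln k}{k^2})$, with a constant that did not match the algorithm.

We also prove that it is NP-hard to properly $3$-color more than $\frac{12}{13}$ of the edges of a $3$-colorable graph, improving the factor $\frac{16}{17}$. Both reductions start from the recently established hardness of $d$-to-$1$ games with perfect completeness, which they use as a black box.
\end{abstract}

\section{Introduction}

\subsection{Problem statement}

In \maxcolor{k} the input is a graph promised to be $k$-colorable. The task is to color its vertices with $k$ colors so that as many edges as possible are \emph{properly colored}, that is, have endpoints of different colors. Without the promise this is \maxcut{k}. As in \cite{GS13}, the first name is reserved for the problem with the promise, so a hardness result for it must have perfect completeness. The number $k\ge3$ is a constant.

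\subsection{Previous results}

The semidefinite programming algorithm of Frieze and Jerrum \cite{FJ97} achieves the factor $1-\frac1k+(2+o(1))\frac{\ln k}{k^2}$. Khot, Kindler, Mossel and O'Donnell \cite{KKMO} proved that \maxcut{k} is Unique Games-hard to approximate within $1-\frac1k+\frac{2\ln k}{k^2}+O(\frac{\ln\ln k}{k^2})$. For $k=3$, Heilman \cite{Heilman} showed that the algorithmic ratio $0.836\ldots$ is exactly optimal under the Unique Games Conjecture, and a proof of that conjecture has since been released \cite{OAI-UG}. Unique games cannot be hard with perfect completeness, however, so these results say nothing about $k$-colorable inputs.

For $k$-colorable inputs, Guruswami and Sinop \cite{GS13} proved NP-hardness factors of $\frac{32}{33}$ for $k=3$ and about $1-\frac1{33k}$ in general. Austrin, O'Donnell, Tan and Wright \cite{AOTW} improved these to $\frac{16}{17}$ and about $1-\frac1{17k}$. Ni \cite{Ni} sharpened the constants for $4\le k\le20$, and records $\frac{16}{17}$ as the best bound known for $3$-colorable graphs.

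Building on Dinur, Mossel and Regev \cite{DMR}, Guruswami and Sinop also derived the factor $1-\frac1k+O(\frac{\ln k}{k^2})$ from Khot's $2$-to-$1$ conjecture \cite{Khot02}. Their analysis gives the coefficient $8$ for $\frac{\ln k}{k^2}$, where the algorithm has $2$. In 2026, Fei, Minzer and Wang \cite{FMW} proved the $4$-to-$1$ conjecture and OpenAI \cite{OAI} proved the $2$-to-$1$ conjecture, both with perfect completeness. The bound of Guruswami and Sinop is therefore unconditional, as noted in \cite{OAI}. To our knowledge it is the best bound known for large $k$. Braverman, Khot and Minzer \cite{BKM} proposed \emph{rich} $2$-to-$1$ games as a source of sharper results with perfect completeness, but neither new theorem asserts richness.

\subsection{Our results}

Let $M_k$ be the expected maximum of $k$ independent standard Gaussians. Our main result (Theorem~\ref{thm:main}) is that \maxcolor{k} is NP-hard to approximate within
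\[
1-\frac1k+\frac{M_k^2}{k^2}+O\Bigl(\frac1{k^2\ln k}\Bigr).
\]
The Frieze--Jerrum algorithm matches this up to the error term (Proposition~\ref{prop:fj}). Expanding $M_k^2$ gives the formula in the abstract. The result is also more precise than the bound of \cite{KKMO} for general graphs.

For $k=3$ we obtain the factor $\frac{12}{13}$ (Theorem~\ref{thm:three}). Known reductions then improve the explicit bounds of \cite{AOTW,Ni} on $k$-colorable graphs for every $k$ (Corollary~\ref{cor:all}). We do not determine the exact threshold for any fixed $k$.

One idea underlies both proofs. A $2$-to-$1$ constraint pairs up the labels of a vertex; let $P_1$ be the matrix that swaps the two labels of each pair. Perfect completeness forces each entry of one query to differ from \emph{both} corresponding entries of the other. In a test that treats the pairs independently, the correlation of linear functions is then $-\frac1{k-1}(I+P_1)$, which can be twice what a unique game would give.

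We add a \emph{decoy}. This is a second random pairing $P_2$, distributed like $P_1$ and commuting with it, across which the queries are \emph{positively} correlated. The correlation becomes $-\frac1{k-1}(I+P_1)(I-P_2)$. A coloring cannot know which pairing will be the real one. The two pairings are almost independent, so with $N=\E P_1=\E P_2$ we get
\[
\E\,(I+P_1)(I-P_2)\approx I-N^2\preceq I .
\]
The factor $2$ disappears on average. The soundness analysis shows that such an average bound is enough.

\begin{remark}
The format of the verifier for large $k$ comes from \cite{KKMO,DMR,GS13}. Making a game smooth by projecting only a few coordinates of a long tuple is due to Khot \cite{KhotSmooth}. We use two groups of results from recent preprints: the games theorems (Theorem~\ref{thm:games}) and an inequality of Mulgund (Theorem~\ref{thm:mulgund}). Theorem~\ref{thm:main} follows from either \cite{FMW} or \cite{OAI}, while Theorem~\ref{thm:three} needs \cite{OAI}. Mulgund's inequality affects only the coefficient of $1/k^2$ (Remark~\ref{rem:union}).
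\end{remark}

\begin{remark}\label{rem:weights}
Each of our verifiers reads two entries of a proof over $k$ colors and checks that they differ. It thus defines a weighted graph of polynomial size whose vertices are the proof locations. Weights can be removed at an arbitrarily small loss while preserving $k$-colorability \cite{CST}, \cite[Remark 2.6]{GS13}. A loop can arise only from an unsatisfiable game, in which case the reduction may output a large clique instead.
\end{remark}

\section{Hardness Results for Small $k$}

We begin with the tools common to both reductions. We then treat three colors and pass to general $k$.

\subsection{Preliminaries}

\begin{definition}
A \emph{$d$-to-$1$ game} $\cL$ is a bipartite multigraph on $U\cup V$ with label sets $\Sigma_U,\Sigma_V$ and a map $\pi_e:\Sigma_V\to\Sigma_U$ for each edge $e=(u,v)$. Every fiber of $\pi_e$ has exactly $d$ elements. A labeling satisfies $e$ if $\pi_e$ sends the label of $v$ to the label of $u$. The largest probability with which a labeling satisfies a random edge is $\opt(\cL)$.
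\end{definition}

\begin{theorem}[\cite{FMW} for $d=4$; \cite{OAI} for $d=2$]\label{thm:games}
Let $d\in\{2,4\}$. For every $\delta>0$ it is NP-hard to distinguish $\opt(\cL)=1$ from $\opt(\cL)\le\delta$, for $d$-to-$1$ games whose label sets have size bounded in terms of $\delta$.
\end{theorem}

Write $[k]=\{1,\dots,k\}$. Norms and inner products of functions are taken in $L^2$ of the uniform measure. A function $f:[k]^\Sigma\to\R^k$, with coordinates $f^1,\dots,f^k$, has the orthogonal decomposition $f=\sum_{S\subseteq\Sigma}f_S$. Here $f_S$ depends only on the variables in $S$ and has mean zero in each of them \cite[Chapter 8]{OD}. The \emph{level-one part} of $f$ is $\sum_a f_{\{a\}}$. We also regard it as a vector indexed by $a\in\Sigma$, whose entries are mean-zero functions on $[k]$. Matrices with columns indexed by $\Sigma$ act on such vectors.

\begin{definition}
Let $\Omega,\Omega'$ be finite sets. A \emph{coupling} is a distribution $\nu$ of pairs $(x,y)\in[k]^\Omega\times[k]^{\Omega'}$ that has uniform marginals and is invariant under renaming the colors. Its \emph{correlation matrix} is
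\[
K(p,p')=\frac{k\Pr[x_p=y_{p'}]-1}{k-1}\qquad(p\in\Omega,\ p'\in\Omega').
\]
Its \emph{maximal correlation} $r(\nu)$ is the maximum of $\E f(x)g(y)$ over real $f,g$ of mean zero and norm one.
\end{definition}

By the symmetry of the colors, mean-zero functions $\phi,\psi$ on $[k]$ satisfy
\begin{equation}\label{eq:K}
\E\,\phi(x_p)\psi(y_{p'})=K(p,p')\ip{\phi}{\psi}.
\end{equation}

Suppose $\Sigma=\Lambda\times\Omega$, and call the copies of $\Omega$ \emph{blocks}. A set $S\subseteq\Sigma$ is \emph{transversal} if it meets each block at most once. Let $f^{[j]}$ be the sum of $f_S$ over transversal sets of size $j$. Thus $f^{[0]}$ is the mean and $f^{[1]}$ is the level-one part. The portion of $f^{[j]}$ living on a given set of $j$ blocks is a vector indexed by $\Omega^j$, so $j$-th tensor powers of matrices act on $f^{[j]}$. Finally, let $\eta_D(f)^2$ be the sum of $\|f_S\|^2$ over the non-transversal sets $S$ that meet at most $D$ blocks.

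The next two lemmas are standard in substance. They are proved in Appendix~\ref{app:prelim}.

\begin{lemma}\label{lem:linear}
Let $f:[k]^{\Lambda\times\Omega}\to\R^k$ and $g:[k]^{\Lambda\times\Omega'}\to\R^k$ have norm at most $1$. Draw $(x,y)$ from a coupling $\nu$ independently on each block. Then
\[
\Bigl|\E\ip{f(x)}{g(y)}-\sum_{j=0}^D\ip{f^{[j]}}{K^{\otimes j}g^{[j]}}\Bigr|\le r(\nu)^D+\eta_D(f)+\eta_D(g).
\]
\end{lemma}

\begin{lemma}\label{lem:clt}
Let $\ell(x)=\sum_a\ell_a(x_a)$, where the $\ell_a:[k]\to\R^k$ have mean zero, $\|\ell\|\le C$, and $\|\ell_a\|\le\tau$ for all $a$. Let $G$ be a centered Gaussian vector with the covariance of $\ell(x)$. Then $|\E\psi(\ell(x))-\E\psi(G)|=O_{k,C}(\tau^{1/3})$ for every $1$-Lipschitz $\psi:\R^k\to\R$.
\end{lemma}

Both soundness proofs use four constants, chosen after $k$ and $d$ in this order: a small threshold $\tau$, a large degree $D$, a large tuple length $n$, and a small soundness $\delta$. We write $\xi$ for any error term that these choices make arbitrarily small, uniformly over the game and the coloring.

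\subsection{Inapproximability of \maxcolor{3}}\label{sec:three}

\begin{theorem}\label{thm:three}
It is NP-hard to distinguish $3$-colorable graphs from graphs in which every $3$-coloring properly colors at most $\frac{12}{13}$ of the edges.
\end{theorem}

\begin{proof}
Take a game from Theorem~\ref{thm:games} with $d=2$. We first make it smooth. Draw $n$ independent edges $e_s=(u_s,v_s)$ and a uniform position $t\in[n]$. The new edge joins $(v_1,\dots,v_n)$ to the vertex consisting of $t$ and the same tuple with $u_t$ in place of $v_t$. Its map applies $\pi_{e_t}$ to position $t$ of a tuple of labels.

The new game is $2$-to-$1$, and it is satisfiable if the old one is. Its value is no larger than that of the old one, as one sees by fixing $t$ and the edges $e_s$ with $s\ne t$. Two distinct tuples of labels can share a fiber for at most one value of $t$. So, writing $(u,v,\pi)$ for a random edge of the new game and reusing the names $\cL,\Sigma_U,\Sigma_V$, we have
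\begin{equation}\label{eq:smooth}
\Pr[\pi(a)=\pi(a')\mid v]\le 1/n\qquad\text{for all }a\ne a'.
\end{equation}

The proof consists of tables $g_u:[3]^{\Sigma_U}\to[3]$ and $f_v:[3]^{\Sigma_V}\to[3]$. Put
\[
\alpha=\tfrac5{41},\qquad\beta=\tfrac{15}{41},\qquad\gamma=\tfrac{21}{41},\qquad\lambda=\tfrac7{12}.
\]
The verifier picks an edge $(u,v,\pi)$ and runs one of three tests.
\begin{itemize}
\item \emph{With probability $\alpha$.} Pick $y$ uniformly. Pick each $y'_b$ independently and uniformly from the two colors other than $y_b$. Check that $g_u(y)\ne g_u(y')$.
\item \emph{With probability $\beta$.} Pick $x$ uniformly and form $x'$ independently on each fiber $\{a,a'\}$ of $\pi$, as follows. With probability $1-\lambda$, change $x_a$ and $x_{a'}$ independently to uniformly random other colors. With probability $\lambda$, exchange them if they differ, and change both to the same uniformly random other color if they are equal. Check that $f_v(x)\ne f_v(x')$.
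\item \emph{With probability $\gamma$.} Pick $x$ uniformly. Pick each $y_b$ independently and uniformly from the colors that $x$ does not use on $\pi^{-1}(b)$. Check that $g_u(y)\ne f_v(x)$.
\end{itemize}
The exchange in the second test plays the part of the decoy. The following lemmas are proved in Appendix~\ref{app:three}.

\begin{lemma}[Completeness]\label{lem:c3}
If $\opt(\cL)=1$, then some proof is always accepted.
\end{lemma}

\begin{lemma}[Soundness]\label{lem:s3}
If $\opt(\cL)\le\delta$, then every proof is rejected with probability at least
\[
\frac\gamma3-\frac9{8\pi}\Bigl(\frac{\beta\lambda}2+\frac{\gamma^2}{8\beta\lambda}\Bigr)-\xi .
\]
\end{lemma}

Apart from $\xi$, this bound equals $\frac1{41}\bigl(7-\frac9{8\pi}\cdot\frac{427}{40}\bigr)>0.0774>\frac1{13}$. Remark~\ref{rem:weights} completes the proof.
\end{proof}

\subsection{Consequences for \maxcolor{k}}

\begin{corollary}\label{cor:all}
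Let $k\ge3$, $L=k-3$ and $c_k=k\bmod3$. It is NP-hard to approximate \maxcolor{k} within any factor greater than
\[
1-\max\Bigl\{\frac1{13(k+c_k)+c_k},\ \frac3{39+26L+3\binom L2}\Bigr\}.
\]
\end{corollary}

\begin{proof}
The reduction of \cite{GS13} turns a gap of $1/A$ for three colors into a gap of $1/(A(k+c_k)+c_k)$ for $k$ colors, where the gap is the fraction of edges miscolored in the {\sc No} case. Taking $A=13$ gives the first term.

For the second we add universal vertices, as in \cite{GS13,Ni}. Take a graph with $M$ edges from Theorem~\ref{thm:three}. Join each of $L$ new vertices to every old vertex $v$ with weight $\deg(v)/3$, and to every other new vertex with weight $M/13$. The total weight is $M(1+\frac{2L}3+\frac1{13}\binom L2)$, and a $3$-colorable graph becomes $k$-colorable. In the {\sc No} case, two new vertices of the same color already cost $M/13$. If the new vertices have distinct colors, then any old vertex sharing one of them can be moved to the best of the three remaining colors at no loss. The cost is again at least $M/13$.
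\end{proof}

For example, the factors $\frac{82}{85}$ and $\frac{119}{122}$ of \cite{Ni} for $k=4,5$ become $\frac{62}{65}$ and $\frac{91}{94}$.

\section{Optimal Hardness for Large $k$}

We first bound a quantity concerning Gaussian maxima. We then construct the noise operator with decoys, and finally give the verifier. Fix $d\in\{2,4\}$. Constants in $O(\cdot)$ are absolute unless marked with a subscript.

\subsection{Gaussian maxima}

Let $Z_1,\dots,Z_k$ be independent standard Gaussians, so that $M_k=\E\max_iZ_i$. Their normalized maximum converges to the Gumbel law, together with its moments \cite{LLR,Pickands}. This gives
\begin{equation}\label{eq:gumbel}
M_k^2=2\ln k-\ln\ln k+2\gamma_E-\ln(4\pi)+o(1),\qquad \mathrm{Var}(\max_iZ_i)=O(1/\ln k).
\end{equation}
Write $s_+=\max(s,0)$ and define
\[
\Gamma_k=\sup\ \E\,(\max_iG_i)_+^2,
\]
where the supremum is over centered Gaussian vectors $(G_1,\dots,G_k)$ with unit variances and arbitrary correlations.

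\begin{theorem}[Mulgund \cite{Mulgund}]\label{thm:mulgund}
Let $Y\in\R^k$ be a centered Gaussian vector with unit variances whose covariance matrix $R$ satisfies $R\succeq\frac1k\mathbf 1\mathbf 1^{\mathsf T}$. Then $\Pr[\max_iY_i\le c]\ge\Pr[\max_iZ_i\le c]$ for every real $c$.
\end{theorem}

\begin{lemma}\label{lem:gamma}
$\Gamma_k\le M_k^2+O(1/\ln k)$.
\end{lemma}

\begin{proof}
Given $G$, take an independent standard Gaussian $G_0$ and put $Y_i=\sqrt{1-1/k}\,G_i+G_0/\sqrt k$. Theorem~\ref{thm:mulgund} applies to $Y$. The function $s_+^2$ is convex and nondecreasing, so
\[
(1-\tfrac1k)\,\E(\max_iG_i)_+^2\le\E(\max_iY_i)_+^2\le\E(\max_iZ_i)^2 .
\]
Now use \eqref{eq:gumbel}.
\end{proof}

\begin{remark}\label{rem:union}
Let $\Pr[Z_1>\theta]=1/k$. A union bound alone gives $\Gamma_k\le\theta^2+k\int_\theta^\infty2s\Pr[Z_1>s]\,ds\le\theta^2+2$, and $\theta^2=2\ln k-\ln\ln k-\ln(4\pi)+o(1)$. So without Theorem~\ref{thm:mulgund} our hardness factor holds with $2$ in place of $2\gamma_E$.
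\end{remark}

For comparison we record the guarantee of the algorithm to the same precision. This is a routine refinement of the analysis in \cite{FJ97}, and is proved in Appendix~\ref{app:fj}.

\begin{proposition}\label{prop:fj}
On a $k$-colorable graph, the Frieze--Jerrum algorithm properly colors an expected fraction at least $1-\frac1k+\frac{M_k^2}{k^2}-O(k^{-5/2})$ of the edges.
\end{proposition}

\subsection{Noise operators with decoys}

A block will be a copy of $\Omega=[d]^d$, of size $m=d^d$. Its first coordinate corresponds to a real constraint and the other $d-1$ to decoys. Let $\Pi_l$ be the orthogonal projection of $\R^\Omega$ that averages over coordinate $l$, and put
\[
\kappa=\frac{d^d}{(d-1)^{d-1}},\qquad B=\kappa\,\Pi_1\prod_{l=2}^d(I-\Pi_l).
\]
The $\Pi_l$ commute, so $B$ is $\kappa$ times an orthogonal projection. Its entries are
\begin{equation}\label{eq:entries}
B(p,p')=\Bigl(\frac{-1}{d-1}\Bigr)^{j},\qquad j=|\{l\ge2:p_l\ne p'_l\}|.
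\end{equation}
For $d=2$ this is the matrix $(I+P_1)(I-P_2)$ of the introduction.

\begin{lemma}\label{lem:noise}
For $k\ge9m^2$ there is a coupling $\nu$ on $[k]^\Omega\times[k]^\Omega$ with rational probabilities, $r(\nu)<1$, and correlation matrix $-B/(k-1)$. In particular, $x_p\ne y_{p'}$ always holds when $p$ and $p'$ agree in coordinates $2,\dots,d$.
\end{lemma}

\begin{proof}
The \emph{pattern} of a string is the partition of $\Omega$ into its color classes. A uniform string has the pattern consisting of singletons with probability $q\ge1-\frac{m^2}{2k}\ge\frac12$. Set
\[
\theta_{p,p'}=\frac{1-B(p,p')}{kq^2}\in\Bigl[0,\frac8k\Bigr].
\]
These numbers sum to less than $1$.

Draw the patterns of $x$ and $y$ independently, each distributed as the pattern of a uniform string. If both consist of singletons, choose at most one pair $(p,p')$, each pair having probability $\theta_{p,p'}$, and merge the class of $p$ in $x$ with the class of $p'$ in $y$. Then give all the classes of $x$ and $y$ distinct colors, uniformly at random.

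Both marginals are uniform, and the distribution is symmetric in $x,y$ and invariant under renaming colors. Moreover $\Pr[x_p=y_{p'}]=q^2\theta_{p,p'}=(1-B(p,p'))/k$. This gives the correlation matrix, and by \eqref{eq:entries} it also gives the last assertion.

Let $T$ be the symmetric Markov operator of $\nu$. Any two strings with disjoint sets of colors are adjacent under $T$. As $k>2m$, any two strings have a constant string as a common neighbor. So all entries of $T^2$ are positive, and $r(\nu)<1$.
\end{proof}

\subsection{The verifier for \maxcolor{k}}

Let $k\ge9m^2$ and let $\cL$ be a $d$-to-$1$ game. For each edge $e$, fix a bijection $\Sigma_V\to\Sigma_U\times[d]$ whose first component is $\pi_e$. The proof contains a table $\chi_\bv:[k]^{\Sigma_V^n}\to[k]$ for every $\bv\in V^n$. Put $\Lambda=\Sigma_U^d\times\Sigma_V^{n-d}$. The verifier proceeds as follows.
\begin{itemize}
\item Pick independent uniform edges $e_t=(u_t,v_t)$ for $t\in[n]$, and let $\bv=(v_1,\dots,v_n)$. Pick a uniformly random sequence of distinct positions $t_1,\dots,t_d\in[n]$.
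\item Apply the bijection of $e_{t_l}$ at position $t_l$, for each $l\in[d]$. This gives an identification $\iota$ of $\Sigma_V^n$ with $\Lambda\times\Omega$, in which coordinate $l$ of $\Omega$ comes from position $t_l$.
\item Replace $e_{t_1}$ by a fresh uniform edge at $u_{t_1}$, keeping all the other edges. This gives a second tuple $\bv'$ and a second identification $\iota'$.
\item Draw $x,y\in[k]^{\Lambda\times\Omega}$ from the coupling of Lemma~\ref{lem:noise}, independently on each block. Accept if and only if $\chi_\bv(x\circ\iota)\ne\chi_{\bv'}(y\circ\iota')$.
\end{itemize}

Let $B_\iota$ be the matrix on $\R^{\Sigma_V^n}$ that acts as $B$ on every block of $\iota$. It has norm $\kappa$, but its average has norm at most about $1$. This is the purpose of the decoys.

\begin{lemma}[Cancellation]\label{lem:cancel}
For every $\bv$, the operator norm of $\E[B_\iota\mid\bv]$ is at most $1+\kappa d^2/n$.
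\end{lemma}

\begin{proof}
Let $\Pi_{t,e}$ be the orthogonal projection of $\R^{\Sigma_V^n}$ that averages position $t$ over the fibers of $\pi_e$. Then
\[
B_\iota=\kappa\,\Pi_{t_1,e_{t_1}}\prod_{l=2}^d(I-\Pi_{t_l,e_{t_l}}).
\]
Consider the distribution of $(t,e)$ in which $t$ is uniform and $e$ is a uniform edge at $v_t$. Given $\bv$, the pairs $(t_l,e_{t_l})$ are $d$ independent samples from it, conditioned on having distinct positions. This condition fails with probability at most $d^2/(2n)$, and a product of orthogonal projections has norm at most $1$. So removing the condition changes the expectation by at most $\kappa d^2/n$ in norm.

For independent samples the expectation is $\kappa A(I-A)^{d-1}$, where $A=\E\,\Pi_{t,e}$ is symmetric with spectrum in $[0,1]$. On that interval $\kappa s(1-s)^{d-1}$ is nonnegative, and its maximum is $1$, attained at $s=1/d$.
\end{proof}

The next two lemmas are proved in Appendix~\ref{app:k}.

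\begin{lemma}[Completeness]\label{lem:ck}
If $\opt(\cL)=1$, then some proof is always accepted.
\end{lemma}

\begin{lemma}[Soundness]\label{lem:sk}
If $\opt(\cL)\le\delta$, then every proof is rejected with probability at least
\[
\frac1k-\frac{\Gamma_k}{k(k-1)}-O\Bigl(\frac{\ln^2k}{k^3}\Bigr)-\xi .
\]
\end{lemma}

Choose the parameters so that $\xi\le k^{-3}$. Combining these lemmas with Theorem~\ref{thm:games}, Lemma~\ref{lem:gamma} and Remark~\ref{rem:weights} gives our main result.

\begin{theorem}\label{thm:main}
There are absolute constants $C$ and $k_0$ such that the following holds for every $k\ge k_0$. It is NP-hard to distinguish $k$-colorable graphs from graphs in which every $k$-coloring properly colors at most a fraction
\[
1-\frac1k+\frac{M_k^2}{k^2}+\frac{C}{k^2\ln k}
\]
of the edges. In particular, unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm for \maxcolor{k} improves on the Frieze--Jerrum guarantee by more than $O(1/(k^2\ln k))$.
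\end{theorem}

\appendix

\section{Proofs of the preliminary lemmas}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
Group the terms $f_S$ and $g_S$ by the set $J$ of blocks that $S$ meets. Groups belonging to different sets $J$ are uncorrelated, as one sees by averaging over a block that lies in just one of the two sets.

On the group of $J$, the conditional expectation operator is a tensor product of $|J|$ operators of norm at most $r(\nu)$. By Cauchy--Schwarz, the groups with $|J|>D$ contribute at most $r(\nu)^D$ in absolute value. In the remaining groups, delete the non-transversal terms of $f$ and then those of $g$. This changes the expectation by at most $\eta_D(f)+\eta_D(g)$. Each surviving term depends on one variable in each of its blocks, so \eqref{eq:K} and the independence of the blocks give the stated sum.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clt}]
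We use Lindeberg's method. Convolving $\psi$ with a Gaussian of width $s$ changes it by $O_k(s)$ and bounds its third derivatives by $O_k(s^{-2})$. Replace the vectors $\ell_a(x_a)$ one at a time by independent Gaussians with the same covariances. Since $|\ell_a(x_a)|\le\sqrt k\,\|\ell_a\|$, both vectors involved in step $a$ have third absolute moment $O_k(\tau\|\ell_a\|^2)$. By Taylor's theorem the total error is $O_k(s+C^2\tau/s^2)$. Take $s=\tau^{1/3}$.
\end{proof}

\section{Proofs from Section~\ref{sec:three}}\label{app:three}

\subsection{Proof of Lemma~\ref{lem:c3}}

Let $\sigma$ be a labeling that satisfies every edge. Put $f_v(x)=x_{\sigma(v)}$ and $g_u(y)=y_{\sigma(u)}$. In the first two tests the queries differ in every coordinate. In the third, $y_{\sigma(u)}\ne x_{\sigma(v)}$ because $\pi(\sigma(v))=\sigma(u)$.\qed

\subsection{Proof of Lemma~\ref{lem:s3}}

Encode color $i$ as the $i$-th unit vector of $\R^3$ minus $(\frac13,\frac13,\frac13)$. For an edge $(u,v,\pi)$ write $f=f_v$ and $g=g_u$ in this encoding. Then $\|f\|^2=\|g\|^2=\frac23$. Each test rejects with probability $\frac13$ plus the expected inner product of its two answers.

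\paragraph{Expansion by levels.}
The blocks are the fibers of $\pi$ on the $V$ side and single labels on the $U$ side. Let $P$ be the matrix that swaps the two labels of a fiber. The three tests use couplings with correlation matrices
\[
-\tfrac12,\qquad K=-\tfrac12(I-\lambda P),\qquad L=-\tfrac12\,(1\ \ 1).
\]
For $K$, note that the exchange step makes $x_a=x'_{a'}$ with probability $\frac23$, which is correlation $\frac12$, while the other step leaves them independent.

The maximal correlations are at most $\frac12$, $\lambda+\frac{1-\lambda}2$ and $\frac{\sqrt3}2$. For the last one, let $\psi$ have mean zero. Then $\E[\psi(y_b)\mid x]$ is the value of $\psi$ at the third color if $x_a\ne x_{a'}$, and is $-\psi(x_a)/2$ otherwise. Its squared norm is $(\frac23+\frac1{12})\|\psi\|^2$.

We have $\eta_D(g)=0$. A set meeting at most $D$ fibers contains at most $2D^2$ pairs, so $\E\,\eta_D(f)^2\le2D^2/n$ by \eqref{eq:smooth}. Define
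\[
C_j=\alpha\bigl(\tfrac12+(-\tfrac12)^j\bigr)\|g^{[j]}\|^2+\beta\ip{f^{[j]}}{(\tfrac12I+K^{\otimes j})f^{[j]}}+\gamma\ip{g^{[j]}}{L^{\otimes j}f^{[j]}}.
\]
The two added terms with coefficient $\frac12$ sum over $j$ to at most $(\alpha+\beta)/3$. Hence Lemma~\ref{lem:linear} bounds the rejection probability by
\begin{equation}\label{eq:rej3}
\rej\ge\frac\gamma3+\sum_{j=0}^D\E\,C_j-\xi .
\end{equation}

\paragraph{Levels other than one.}
We show that $C_j\ge0$ for $j\ne1$. The matrix $K$ has eigenvalue $-\frac5{24}$ on symmetric vectors and $-\frac{19}{24}$ on antisymmetric ones. The matrix $L$ has norm $2^{-1/2}$ and kills antisymmetric vectors.

Write $f^{[j]}=f^++f^-$, where $f^+$ is the orthogonal projection onto the vectors that are symmetric in every block. Then $K^{\otimes j}$ preserves this splitting and $L^{\otimes j}f^-=0$. For $j\ne1$, all eigenvalues of $K^{\otimes j}$ are at least $-(\frac{19}{24})^3>-\frac12$, so $f^-$ contributes a nonnegative amount. With $X=\|g^{[j]}\|$ and $Y=\|f^+\|$ we get
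\[
C_j\ge\alpha\bigl(\tfrac12+(-\tfrac12)^j\bigr)X^2+\beta\bigl(\tfrac12+(-\tfrac5{24})^j\bigr)Y^2-\gamma\,2^{-j/2}XY .
\]
This form is nonnegative provided that
\[
\frac{\gamma^2}{\alpha\beta}\le2^{j+2}\bigl(\tfrac12+(-\tfrac12)^j\bigr)\bigl(\tfrac12+(-\tfrac5{24})^j\bigr).
\]
The left side is $5.88$. The right side is $9$ for $j=0$, exceeds $6$ for $j=2$, and is at least $12(\frac12-(\frac5{24})^3)>5.89$ for $j\ge3$.

\paragraph{Level one.}
Put $c=f^{[1]}$ and $h=g^{[1]}$, and let $(Sc)_b=\sum_{a\in\pi^{-1}(b)}c_a$. Then
\[
C_1=\frac{\beta\lambda}2\ip c{Pc}-\frac\gamma2\ip h{Sc}.
\]
Call an entry of $c$ or $h$ \emph{large} if its norm exceeds $\tau$. Let $\bar c$ and $\bar h$ be obtained by setting the large entries to zero. We check that passing to $\bar c,\bar h$ changes $\E\,C_1$ by only $\xi$.

Given $v$, there are at most $\tau^{-2}$ large entries $c_a$. For each of them, \eqref{eq:smooth} gives $\E\|(Pc)_a\|^2\le1/n$. So $\ip c{Pc}$ changes by at most $2\tau^{-2}n^{-1/2}$ in expectation.

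Call the edge \emph{matched} if some $a$ has both $\|c_a\|>\tau^2$ and $\|h_{\pi(a)}\|>\tau^2$. Each vertex has at most $\tau^{-4}$ entries of norm above $\tau^2$. Labeling each vertex by a random such entry satisfies a matched edge with probability at least $\tau^8$. So an edge is matched with probability at most $\delta\tau^{-8}$, and on such edges the change in $\ip h{Sc}$ is bounded by a constant.

On an unmatched edge, every affected term $\ip{h_{\pi(a)}}{c_a}$ has one large factor and one factor of norm at most $\tau^2$. The norms of the large entries of $c$ sum to at most $1/\tau$, and likewise for $h$. So $\ip h{Sc}$ changes by at most $3\tau$.

Now $\ip{\bar c}{P\bar c}=\|S\bar c\|^2-\|\bar c\|^2$. Minimizing over the value of $\|S\bar c\|$ gives
\begin{equation}\label{eq:C1}
\E\,C_1\ge-\frac{\beta\lambda}2\,\E\|\bar c\|^2-\frac{\gamma^2}{8\beta\lambda}\,\E\|\bar h\|^2-\xi .
\end{equation}

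It remains to show that $\|\bar c\|^2$ and $\|\bar h\|^2$ are at most $\frac9{8\pi}+\xi$. This is the three-part bound of Khot and Naor \cite{KN}, and we include the argument. Let $W=\|\bar c\|^2$, and let $G\in\R^3$ be centered Gaussian with the covariance of $\bar c(x)$. The coordinates of $\bar c(x)$ sum to zero, so by Lemma~\ref{lem:clt},
\[
W=\ip f{\bar c}\le\E\max_i\bar c^{\,i}(x)\le\E\max_iG_i+\xi .
\]
The range of three numbers is half the sum of their pairwise distances, and $\sum_{i<j}\E(G_i-G_j)^2=3W$. By the symmetry of $G$ and Cauchy--Schwarz,
\[
\E\max_iG_i=\frac14\sum_{i<j}\E|G_i-G_j|\le\frac14\sqrt{\frac2\pi}\,\sqrt{9W}.
\]
Thus $W\le\frac9{8\pi}+\xi$. The same argument applies to $\bar h$. Substituting in \eqref{eq:C1} and \eqref{eq:rej3} proves the lemma.\qed

\section{Analysis of the verifier for large $k$}\label{app:k}

\subsection{Proof of Lemma~\ref{lem:ck}}

Let $\sigma$ be a labeling that satisfies every edge. Put $\sigma(\bv)=(\sigma(v_1),\dots,\sigma(v_n))$, and let $\chi_\bv$ return the entry indexed by $\sigma(\bv)$. The old and the new edge at position $t_1$ both project the label of their $V$-endpoint to $\sigma(u_{t_1})$, and all other edges are unchanged. So $\iota(\sigma(\bv))$ and $\iota'(\sigma(\bv'))$ lie in the same block and agree in coordinates $2,\dots,d$ of $\Omega$. By Lemma~\ref{lem:noise}, the two answers differ.\qed

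\subsection{Proof of Lemma~\ref{lem:sk}}

Let $F_\bv$ be the unit vector of $\R^k$ indicating the color $\chi_\bv$. Let $\mu_\bv$ be its mean and $c_\bv$ its level-one part. Define the \emph{context} to be
\[
w=\bigl(t_1,\dots,t_d,\ u_{t_1},\ (e_t)_{t\ne t_1}\bigr).
\]
Given $w$, the pairs $(\bv,\iota)$ and $(\bv',\iota')$ are independent and identically distributed. From now on we move between $\Sigma_V^n$ and $\Lambda\times\Omega$ by $\iota$ without comment, and $B$ acts on every block.

Put $g_w=\E[F_\bv\mid w]$. This is a function from $[k]^{\Lambda\times\Omega}$ to the probability simplex. Its mean is $\mu_w=\E[\mu_\bv\mid w]$ and its level-one part is $c_w=\E[c_\bv\mid w]$. The rejection probability is
\[
\rej=\E_w\,\E_{x,y}\ip{g_w(x)}{g_w(y)}.
\]

\paragraph{Step 1: only level one matters.}
Fix $\bv$ and two distinct elements of $\Sigma_V^n$. They can share a block only if a fixed position where they differ is among $t_1,\dots,t_d$. This has probability $d/n$. A set meeting at most $D$ blocks has at most $Dm$ elements, so by convexity
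\[
\E\,\eta_D(g_w)^2\le\E\,\eta_D(F_\bv)^2\le(Dm)^2d/n .
\]
Apply Lemma~\ref{lem:linear} with $K=-B/(k-1)$. Since $B\succeq0$, the even levels contribute nonnegative amounts. The odd levels $j\ge3$ together contribute at least $-(\kappa/(k-1))^3$. Put $\Delta_w^i=\mu_w^i-\frac1k$, so that $\sum_i(\mu_w^i)^2=\frac1k+\sum_i(\Delta_w^i)^2$. Then
\begin{equation}\label{eq:step1}
\rej\ge\frac1k+\E\sum_{i=1}^k\Bigl((\Delta_w^i)^2-\frac{\ip{c_w^i}{Bc_w^i}}{k-1}\Bigr)-O(k^{-3})-\xi .
\end{equation}

\paragraph{Step 2: influential contexts are rare.}
Call $w$ \emph{influential} if some entry $(c_w)_a$ has norm greater than $\tau$, and fix such an $a=a(w)$. Entries of $c_\bv$ have norm at most $1$. So, given an influential $w$, we have $\|(c_\bv)_a\|\ge\tau/2$ with probability at least $\tau/2$. Each $\bv$ has at most $4/\tau^2$ entries of that size.

We label $\cL$ as follows. Draw the positions and the edges $e_t$ with $t\ne t_1$ once and for all. A vertex $u$, placed at position $t_1$, completes these data to a context $w$. If $w$ is influential, $u$ takes the $\Sigma_U$-component of $a(w)$ that belongs to position $t_1$. A vertex $v$, placed at position $t_1$, completes the data to a tuple $\bv$. It picks a random index of an entry of $c_\bv$ with norm at least $\tau/2$, if there is one, and takes the component of that index at position $t_1$. All other vertices are labeled arbitrarily.

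This satisfies a random edge with probability at least $\Pr[w\text{ influential}]\cdot\tau^3/8$. Hence $w$ is influential with probability at most $8\delta/\tau^3$. As $\sum_i\ip{c_w^i}{Bc_w^i}\le\kappa$, we may drop these contexts from \eqref{eq:step1} at a cost of $\xi$.

\paragraph{Step 3: heavy and light colors.}
Since $0\le g_w^i\le1$, we have $\ip{c_w^i}{Bc_w^i}\le\kappa\mu_w^i$. If $\mu_w^i>8\kappa/k$, then
\[
\frac{\ip{c_w^i}{Bc_w^i}}{k-1}\le\frac{2\kappa\mu_w^i}k\le\frac{(\mu_w^i)^2}4\le(\Delta_w^i)^2,
\]
so this term of \eqref{eq:step1} is nonnegative. Call $(w,i)$ \emph{light} if $w$ is not influential and $\mu_w^i\le8\kappa/k$. Define $z_w^i=B^{1/2}c_w^i$ for light pairs and $z_w^i=0$ for all others, and let $Q=\E\sum_i\|z_w^i\|^2$. Then
\begin{equation}\label{eq:step3}
\rej\ge\frac1k+\E\sum_{i:\,(w,i)\text{ light}}(\Delta_w^i)^2-\frac Q{k-1}-O(k^{-3})-\xi .
\end{equation}

We also need a crude bound for a single light pair. Let $s=\|c_w^i\|$ and $\theta=\sqrt{2\ln k}$, so that $\E(Z_1-\theta)_+\le1/k$. By Lemma~\ref{lem:clt},
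\[
s^2=\ip{g_w^i}{c_w^i}\le\mu_w^i\,s\theta+\E\bigl(c_w^i(x)-s\theta\bigr)_+\le s\Bigl(\mu_w^i\theta+\frac1k\Bigr)+\xi .
\]
Thus $s\le\mu_w^i\theta+\frac1k+\xi$, and
\begin{equation}\label{eq:crude}
\|z_w^i\|^2\le\kappa s^2\le O\Bigl(\frac{\ln k}{k^2}\Bigr)+\xi .
\end{equation}

\paragraph{Step 4: the sharp bound on $Q$.}
The cancellation lemma averages over contexts with $\bv$ fixed, so we transfer $Q$ to the tables $F_\bv$. Define level-one functions on $[k]^{\Sigma_V^n}$ by
\[
\ell_\bv^i=\E\bigl[B^{1/2}z_w^i\mid\bv\bigr],\qquad s_{\bv,i}=\|\ell_\bv^i\| .
\]
We have $\|z_w^i\|^2=\ip{c_w^i}{B^{1/2}z_w^i}$ for every pair, and $c_w=\E[c_\bv\mid w]$. Therefore
\begin{equation}\label{eq:dual}
Q=\E\sum_i\ip{c_\bv^i}{B^{1/2}z_w^i}=\E_\bv\,\E_x\sum_iF_\bv^i(x)\,\ell_\bv^i(x),
\end{equation}
where $x$ is uniform. By Cauchy--Schwarz,
\[
s_{\bv,i}^2=\E\bigl[\ip{B_\iota^{1/2}\ell_\bv^i}{z_w^i}\mid\bv\bigr]\le\ip{\ell_\bv^i}{\E[B_\iota\mid\bv]\,\ell_\bv^i}^{1/2}\;\E\bigl[\|z_w^i\|^2\mid\bv\bigr]^{1/2}.
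\]
Lemma~\ref{lem:cancel} now gives $s_{\bv,i}^2\le(1+\kappa d^2/n)\,\E[\|z_w^i\|^2\mid\bv]$. Multiply by $\mu_\bv^i$, sum over $i$, take expectations, and use $\E[\mu_\bv\mid w]=\mu_w$. This yields
\begin{equation}\label{eq:weighted}
\E\sum_i\mu_\bv^is_{\bv,i}^2\le\E\sum_i\mu_w^i\|z_w^i\|^2+\xi=\frac Qk+\E\sum_i\Delta_w^i\|z_w^i\|^2+\xi .
\end{equation}

Since $F_\bv(x)$ is a probability vector, for every $x$ we have
\begin{equation}\label{eq:point}
\sum_iF_\bv^i(x)\ell_\bv^i(x)\le\frac k2\sum_iF_\bv^i(x)s_{\bv,i}^2+\max_i\Bigl(\ell_\bv^i(x)-\frac k2s_{\bv,i}^2\Bigr).
\end{equation}
The function $\ell_\bv=(\ell_\bv^1,\dots,\ell_\bv^k)$ has norm at most $\kappa$. Each of its entries has norm at most $m\tau$, because only non-influential contexts contribute and the entries of $B$ lie in $[-1,1]$.

The maximum in \eqref{eq:point} is a $1$-Lipschitz function of $\ell_\bv(x)$. By Lemma~\ref{lem:clt}, at a cost of $\xi$ in its expectation we may replace $\ell_\bv^i(x)$ by $s_{\bv,i}G_i$, for some centered Gaussian vector $G$ with unit variances. For all $s\ge0$ we have $sG_i-\frac k2s^2\le(G_i)_+^2/(2k)$. So the expected maximum is at most $\Gamma_k/(2k)+\xi$. Combining \eqref{eq:dual}, \eqref{eq:weighted} and \eqref{eq:point},
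\[
Q\le\frac Q2+\frac k2\,\E\sum_i\Delta_w^i\|z_w^i\|^2+\frac{\Gamma_k}{2k}+\xi,
\qquad\text{that is,}\qquad
Q\le\frac{\Gamma_k}k+k\,\E\sum_i\Delta_w^i\|z_w^i\|^2+\xi .
\]

\paragraph{Step 5: conclusion.}
Substituting this in \eqref{eq:step3} gives
\[
\rej\ge\frac1k-\frac{\Gamma_k}{k(k-1)}+\E\sum_{i:\,(w,i)\text{ light}}\Bigl((\Delta_w^i)^2-\frac k{k-1}\Delta_w^i\|z_w^i\|^2\Bigr)-O(k^{-3})-\xi .
\]
Completing the square shows that each summand is at least $-\|z_w^i\|^4$. There are at most $k$ summands, so by \eqref{eq:crude} their sum is at least $-O(\ln^2k/k^3)-\xi$.\qed

\section{Proof of Proposition~\ref{prop:fj}}\label{app:fj}

Put $\rho=-1/(k-1)$. On a $k$-colorable graph, the semidefinite program yields unit vectors with inner product $\rho$ on every edge, up to an arbitrarily small error. The algorithm draws $k$ independent Gaussian vectors and colors each vertex by the one having the largest inner product with its vector.

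Let $A_i\subseteq\R^k$ be the set where coordinate $i$ is largest. An edge is miscolored exactly when two $\rho$-correlated standard Gaussian vectors fall in the same $A_i$. This has probability $\sum_{j\ge0}\rho^jW_j$, where $W_j$ is the total squared norm of the degree-$j$ Hermite parts of the $k$ indicators $1_{A_i}$.

We have $W_0=1/k$ and $\sum_jW_j=1$. By symmetry, $\E[1_{A_i}(Z)Z_i]=M_k/k$. The sum $\sum_lZ_l$ is independent of which coordinate is largest, so $\E[1_{A_i}(Z)Z_l]=-M_k/(k(k-1))$ for $l\ne i$. Hence $W_1=M_k^2/(k-1)$.

By hypercontractivity \cite[Chapters 9 and 11]{OD}, the degree-two part of $1_{A_i}$ has norm at most $3\|1_{A_i}\|_{4/3}=3k^{-3/4}$. So $W_2\le9k^{-1/2}$. The probability of miscoloring is therefore at most
\[
\frac1k-\frac{M_k^2}{(k-1)^2}+\frac{9}{\sqrt k\,(k-1)^2}+\frac1{(k-1)^3}\le\frac1k-\frac{M_k^2}{k^2}+O(k^{-5/2}),
\]
as claimed.\qed

\end{document}
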